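\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Sp}{\mathrm{Sp}}
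\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Four}{\mathrm{Four}}

\begin{document}

\title[Generic character sheaves on spherical varieties]{Stationary phase and generic character sheaves on spherical varieties over a finite ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a stationary phase theorem for $\ell$-adic sheaves on the Greenberg transforms of smooth schemes over $\cO/\pi^r$, for every $r\geq2$ and in every characteristic. It says that a pull-push functor preserves perversity and simplicity under conditions on a Lagrangian correspondence between the cotangent bundles of the special fibres. Lusztig's conjecture on generic character sheaves is a special case, and extends to non-reductive groups. We use the theorem to construct generic character sheaves for spherical varieties. When the generic stabiliser is connected, we classify the simple equivariant perverse sheaves with the same wave front set, and we show that the characteristic functions form an orthogonal basis of the corresponding part of the Hecke algebra, in non-split as well as split series.
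\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Lusztig's character sheaves \cite{Lus85} are perverse because the Grothendieck--Springer map is proper and small. Let $\cO$ be a complete discrete valuation ring with uniformiser $\pi$ and residue field $\mathbb{F}_q$. For a reductive group over $\cO/\pi^r$, $r\geq2$, the analogous map has neither property. Lusztig nevertheless conjectured in \cite{Lus06} that the direct image of a generic rank one local system is a shifted simple perverse sheaf. In this paper we show that this is an instance of a general theorem about smooth schemes over $\cO/\pi^r$, in which no group appears. We then use that theorem to extend the theory of generic character sheaves from groups to spherical varieties.

\vspace{2mm} Lusztig treated small values of $r$ in \cite{Lus17} by a Fourier transform. Chen \cite{Che16} introduced another complex for even $r$, built on the arithmetic radical, and proved that it is simple perverse for $r=2$ in very good characteristic. He also obtained a Frobenius reciprocity, conditional on a property of his restriction functor. Bezrukavnikov and Chan \cite{BC24} proved Lusztig's conjecture by showing that generic parabolic induction is a $t$-exact equivalence; their proof uses a Mackey formula and the Harish-Chandra transform. See \cite{INY25} for a second construction and \cite{Yu26} for characteristic functions. These works concern a group acting on itself by conjugation. For $r=1$ there are also character sheaves on symmetric spaces, due to Ginzburg \cite{Gin89} and Grojnowski \cite{Gro92}. We know of no analogue of these for $r\geq2$.

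\vspace{2mm} Our main result is Theorem~\ref{main}. Take morphisms $\mathbf{Z}\leftarrow\mathbf{Y}\rightarrow\mathbf{X}$ of smooth schemes, and a phase on $\mathbf{Y}$, that is, the pull-back of a character sheaf from a commutative group. They define a functor from sheaves on the Greenberg transform of $\mathbf{Z}$ to sheaves on that of $\mathbf{X}$. They also define a correspondence between the cotangent bundles of the special fibres. If this correspondence is smooth of the expected dimension on the side of $\mathbf{Z}$ and finite on the side of $\mathbf{X}$, then the functor is $t$-exact. If moreover it has connected fibres on the first side and is injective on the second, then the functor preserves simple objects. No properness of $\mathbf{Y}\rightarrow\mathbf{X}$ is needed, and the hypotheses only involve the special fibres.

\vspace{2mm} The statement is modelled on the quantised contact transformations of \cite{KS90}. For functions, it corresponds to the classical stationary phase method modulo prime powers (see \cite{Hei85} and \cite{DF97}). The use of a Fourier transform along congruence subgroups comes from \cite{Lus17} and \cite{Che16}.

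\vspace{2mm} Sections~\ref{sec:wf} and \ref{sec:quad} contain preliminaries on wave front sets and quadratic local systems, and Section~\ref{sec:main} contains the proof of the main result. Section~\ref{sec:groups} applies it to smooth affine groups, reductive or not. In Section~\ref{sec:sph} we construct generic character sheaves for a spherical variety $\mathbf{X}$. They are equivariant sheaves on $\mathbf{X}\times\mathbf{X}$; we prove that they are simple perverse, and we prove a classification (Theorem~\ref{sph}). In Section~\ref{sec:fun} we show that their characteristic functions form an orthogonal basis (Theorem~\ref{basis}). Section~\ref{sec:res} proves the property of the restriction functor expected in \cite[Section 7]{Che16}. The limits of our results are described in Section~\ref{sec:rem}.

\vspace{2mm} Conventions: Put $k=\overline{\mathbb{F}}_q$ and $R_i=\cO^{\mathrm{ur}}/\pi^i$. We fix $r\geq2$ and put $l=\lfloor r/2\rfloor$, $l'=r-l$. Unless stated otherwise, a bold letter $\mathbf{X}$ denotes a smooth $R_r$-scheme of pure relative dimension $d_X$, whose special fibre $\bar{X}$ is quasi-projective. We write $X_i$ for the perfection of the Greenberg transform of $\mathbf{X}\otimes R_i$, and $X=X_r$; thus $X_i(k)=\mathbf{X}(R_i)$. We regard $R_i$ itself as a perfect ring scheme. For sheaves on perfect varieties, and smooth morphisms between them, see \cite[Appendix A]{Zhu17}. Points are $k$-points, and gothic letters denote Lie algebras of special fibres. For a group scheme, $G^i$ is the kernel of $G\rightarrow G_i$, and $G^0=G$. We write $\cD(X)=D^b_c(X,\Ql)$, and $\DD$ for Verdier duality. Functors are derived and Tate twists are omitted. The notation $K\sim K'$ means isomorphism up to a shift. A \emph{line} is a local system of rank one.

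\section{Wave front sets}\label{sec:wf}

For $i\leq j\leq\min(2i,r)$, the map $X_j\rightarrow X_i$ is a torsor under the pull-back of $(T\mathbf{X})_{j-i}$. We write the action as $x+\pi^iv$. A \emph{chart} of $\mathbf{X}$ is an affine open subscheme with an \'etale map to affine space. Every finite set of points of $\bar X$ lies in a chart. On a chart one can add any element of $(\pi R_r)^{d_X}$ to a point of $X$, and Teichm\"uller expansions of the coordinates give a section of each $X\rightarrow X_i$.

\begin{remark}\label{facts}
We use the following standard facts.
\begin{itemize}
\item[(P1)] If $\mathbf{X}\rightarrow\mathbf{Z}$ is smooth of relative dimension $e$, then $X_i\rightarrow X_1\times_{Z_1}Z_i$ is a tower of affine space bundles of total rank $(i-1)e$. If $\mathbf{X}\rightarrow\mathbf{Z}$ is unramified, this map is a closed immersion.
\item[(P2)] If $f$ is smooth of relative dimension $e$, then $f^*[e]$ is $t$-exact and commutes with $\DD$. If the fibres are non-empty and connected, it is fully faithful on perverse sheaves and preserves simplicity \cite[4.2.5, 4.2.6]{BBD}.
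\item[(P3)] If $f$ is finite, then $f_!$ is $t$-exact and commutes with $\DD$. If $f$ is also injective, then $f_!$ is fully faithful and preserves simplicity.
\item[(P4)] The restriction of a simple perverse sheaf to an open subset is simple or zero. If it is non-zero, it determines the sheaf.
\end{itemize}
\end{remark}

Fix a character $\psi\colon\cO/\pi^r\rightarrow\Ql^{\times}$ which is non-trivial on $\pi^{r-1}\cO$. By the Lang isogeny it defines a multiplicative line on the additive group $R_r$. Its pull-back by a morphism $f$ is denoted by $\Psi(f)$. The multiplicative lines on $R_i^d$ are the $\Psi(\pi^{r-i}\langle\eta,v\rangle)$ with $\eta\in R_i^d$, and these are pairwise non-isomorphic. This follows by d\'evissage from the case of $\mathbb{G}_a$; see \cite{BD06}. For a perfect variety $S$, let
\[
\Four\colon\cD(S\times R_i^d)\longrightarrow\cD(S\times R_i^d)
\]
be the $!$-integral transform over $S$ with kernel $\Psi(-\pi^{r-i}\langle\eta,v\rangle)[id]$. For $i=1$ it is the transform of \cite{Lau87}, which we also use on vector bundles. The next lemma is well known.

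\begin{lemm}\label{fourier}
$\Four$ is a $t$-exact equivalence, whose inverse is the transform for $\psi^{-1}$. Verdier duality interchanges the transforms for $\psi$ and $\psi^{-1}$.
\end{lemm}
\begin{proof}
Inversion follows from the vanishing of the compactly supported cohomology of a non-trivial multiplicative line. By Artin's theorem \cite[4.1.2]{BBD} both transforms are left $t$-exact. Being mutually inverse, they are $t$-exact. The $*$-version of $\Four$ is right adjoint to $\Four^{-1}$, so it is isomorphic to $\Four$. This gives the last assertion.
\end{proof}

\begin{defi}
For $K\in\cD(X)$, a point $x\in X$ with image $\bar x\in\bar X$, and $\eta\in T^*_{\bar x}\bar X$, put
\[
K_{x,\eta}=R\Gamma_c\big(T_{\bar x}\bar X,\ K(x+\pi^{r-1}v)\otimes\Psi(-\pi^{r-1}\langle\eta,v\rangle)\big).
\]
The \emph{wave front set} $\WF(K)\subseteq T^*\bar X$ is the closure of the set of $(\bar x,\eta)$ such that $K_{x,\eta}\neq0$ for some $x$ above $\bar x$. For $\Omega\subseteq T^*\bar X$ closed, $\cD_{\Omega}(X)$ is the full subcategory of the $K$ with $\WF(K)\subseteq\Omega$.
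\end{defi}

On a chart, a section $s$ of $X\rightarrow X_{l'}$ identifies $X$ with $X_{l'}\times R_l^{d_X}$. So $K$ has a Fourier transform $\widehat{K}$, which is a complex on the part of
\[
\widehat{X}:=X_{l'}\times_{X_l}(T^*\mathbf{X})_l
\]
above the chart. Another choice of coordinates or of $s$ tensors $\widehat K$ with a line. The projection $\widehat X\rightarrow(T^*\mathbf X)_l$ is an isomorphism for even $r$, and a torsor under $T\bar X$ for odd $r$. Let $\Sp(K)\subseteq(T^*\mathbf X)_l$ be the set of points above which $\widehat K$ has a non-zero stalk. It is independent of all choices.

\vspace{2mm} On a fibre of $X\rightarrow X_{l'}$, the complex $x\mapsto K_{x,\eta}$ is a convolution of $K$. Its Fourier transform is a shift of the restriction of $\widehat K$ to the covectors reducing to $\eta$. Therefore $\WF(K)$ is the closure of the image of $\Sp(K)$. For an open subset $\cV\subseteq T^*\bar X$ lying above a chart, we write $\widehat K|_{\cV}$ for the restriction of $\widehat K$ to the preimage of $\cV$.

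\begin{lemm}\label{local}
\begin{itemize}
\item[(i)] $\WF(K)$ is the union of the wave front sets of the simple constituents of the ${}^pH^i(K)$. It is empty only if $K=0$.
\item[(ii)] If $K$ is simple perverse, then $\WF(K)$ is irreducible. If $\cV$ meets $\WF(K)$, then $\widehat K|_{\cV}$ is simple and determines $K$ among simple perverse sheaves.
\item[(iii)] Let $K$ be perverse with $\WF(K)$ irreducible. If every point of $\WF(K)$ has a neighbourhood $\cV$ with $\widehat K|_{\cV}$ simple, then $K$ is simple.
\end{itemize}
\end{lemm}
\begin{proof}
Part (i) follows from Lemma~\ref{fourier}. If $K$ is simple, then above each chart $\widehat K$ is simple or zero, so $\WF(K)$ is irreducible or empty there. The support of $K$ is irreducible, so any two non-empty pieces of $\WF(K)$ of this kind meet. With (P4) this proves (ii). In (iii), some constituent $K_1$ has $\WF(K_1)=\WF(K)$. Suppose that there is a second constituent $K_2$, counted with multiplicity. Then $\widehat K|_{\cV}$ has length at least two whenever $\cV$ meets $\WF(K_2)$, a contradiction.
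\end{proof}

\section{Quadratic local systems}\label{sec:quad}

This section is needed only for odd $r$. It is arranged so that characteristic $2$ is not an exception. Let $V$ be a vector bundle on a perfect variety $S$, and let $H$ be a symmetric bilinear form on $V$, also viewed as a map $V\rightarrow V^*$. A line $\cQ$ on $V$ is \emph{quadratic with form $H$} if
\[
\cQ(v+w)\cong\cQ(v)\otimes\cQ(w)\otimes\Psi(\pi^{r-1}H(v,w))\quad\text{on }V\times_SV.
\]

\begin{lemm}\label{gauss}
\begin{itemize}
\item[(i)] Every symmetric bilinear form on a $k$-vector space is the form of a quadratic line.
\item[(ii)] If $H$ is non-degenerate, then $\Four(\cQ)$ is a line.
\end{itemize}
\end{lemm}
\begin{proof}
(i) Such a form is a sum of forms $f(v)f(w)$ with $f$ linear, so it is enough to treat the form $vw$ on $k$. In $(k[\tau]/\tau^3)^{\times}$ we have
\[
1+\tau(v+w)=(1+\tau v)(1+\tau w)(1-\tau^2vw).
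\]
Choose a character of $(\mathbb{F}_q[\tau]/\tau^3)^{\times}$ sending $1-\tau^2c$ to $\psi(\pi^{r-1}c)$, and pull back the associated line by $v\mapsto1+\tau v$.

(ii) Let $\gamma(\cQ)\in\cD(S)$ be the $!$-direct image of $\cQ[\operatorname{rk}V]$. Translation by $w$ gives
\[
\Four(\cQ)(Hw)\cong\cQ(-w)^{-1}\otimes\gamma(\cQ).
\]
The same computation for the inverse transform gives $\gamma(\cQ)\otimes\gamma(\cQ^{-1})\cong\Ql$. Thus $\gamma(\cQ)$ is invertible, hence a shifted line. The shift is zero by Lemma~\ref{fourier}, applied to one fibre.
\end{proof}

Let $V_Z\xleftarrow{b}V_Y\xrightarrow{a}V_X$ be maps of trivial vector bundles on $S$, of ranks $d_Z$, $d_Y$, $d_X$. Let $\cQ$ be a quadratic line on $V_Y$ with form $H$. Consider the following two conditions at a point of $S$, where $H_0$ is a constant symmetric form on $V_X$.
\begin{itemize}
\item[(Q1)] The map $V_Y\oplus V_X^*\rightarrow V_Z\oplus V_Y^*$, $(v,\eta)\mapsto(bv,Hv-a^t\eta)$, is surjective.
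\item[(Q2)] The form $H+a^tH_0a$ is non-degenerate on $\ker b$.
\end{itemize}

\begin{lemm}\label{linear}
\begin{itemize}
\item[(i)] If (Q1) holds at finitely many given points, then there is an $H_0$ such that (Q2) holds at all of them.
\item[(ii)] Suppose that (Q1) and (Q2) hold on $S$. Then
\[
\mathsf{T}\colon\cD(V_Z)\rightarrow\cD(V_X),\qquad K\mapsto a_!(b^*K\otimes\cQ)[d_Y-d_Z]
\]
is $t$-exact and fully faithful, and it preserves simple perverse sheaves. Verdier duality interchanges it with the functor for $\cQ^{-1}$.
\end{itemize}
\end{lemm}
\begin{proof}
(i) Condition (Q2) is open in $H_0$, so it is enough to treat one point. Let $N$ be the radical of $H$ on $\ker b$. By (Q1) we have $V_Y^*=H(\ker b)+a^tV_X^*$, so $a$ is injective on $N$. Choose $H_1$ non-degenerate on $a(N)$. The determinant of $H+c\,a^tH_1a$ on $\ker b$ is a polynomial in $c$ in which $c^{\dim N}$ has a non-zero coefficient. Take $H_0=cH_1$ with $c$ general.

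(ii) By Lemma~\ref{gauss}(i) there is a quadratic line $\cQ_0$ on $V_X$ with form $H_0$. Replacing $\cQ$ by $\cQ\otimes a^*\cQ_0$ tensors $\mathsf T$ with $\cQ_0$ and preserves (Q1). So we may assume that $H$ is non-degenerate on $\ker b$. The orthogonal complement of $\ker b$ is identified with $V_Z$ by $b$, and $\cQ\cong\cQ_1\boxtimes\cQ_2$ on $V_Y=V_Z\oplus\ker b$. Let $a_1$ and $a_2$ be the restrictions of $a$ to the two summands. Then
\[
\Four(\mathsf TK)\cong(a_1^t)^*\Four(K\otimes\cQ_1)[d_X-d_Z]\otimes(a_2^t)^*\Four(\cQ_2).
\]
The last factor is a line by Lemma~\ref{gauss}(ii). The linear forms in $H(\ker b)$ vanish on $V_Z$, so $a_1^t$ is surjective by (Q1). Thus $a_1^t$ is an affine space bundle of rank $d_X-d_Z$. All assertions now follow from Lemma~\ref{fourier} and (P2).
\end{proof}

\section{Simple perversity}\label{sec:main}

Let $\mathbf{A}$ be a commutative smooth affine group scheme with connected special fibre, and let $E$ be a multiplicative line on $A$. On $A^{l'}$ it has the form $\Psi(\pi^{l'}\langle dE,v\rangle)$ for a unique $dE\in\mathrm{Lie}(\mathbf A)^*\otimes R_l$. We view $dE$ as an invariant $1$-form, and denote its reduction by $\overline{dE}\in\fa^*$.

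\begin{defi}
A \emph{phase} on $\mathbf{Y}$ is a line $\cL=\varphi^*E$ on $Y$, given by a morphism $\varphi\colon\mathbf{Y}\rightarrow\mathbf{A}$ and a multiplicative line $E$. Its \emph{differential} is the $1$-form $\alpha=\varphi^*dE$ on $\mathbf Y\otimes R_l$.
\end{defi}

Since $2l'\geq r$, we have
\begin{equation}\label{first}
\cL(y+\pi^{l'}v)\cong\cL(y)\otimes\Psi(\pi^{l'}\langle\alpha_y,v\rangle).
\end{equation}
If $r$ is odd, then on a chart we also have
\begin{equation}\label{second}
\cL(y+\pi^lv+\pi^lw)\otimes\cL(y)\cong\cL(y+\pi^lv)\otimes\cL(y+\pi^lw)\otimes\Psi\Big(\pi^{r-1}\sum_{i,j}(\partial_i\alpha_j)v_iw_j\Big).
\end{equation}
Indeed, $\varphi(y+v+w)\varphi(y)\varphi(y+v)^{-1}\varphi(y+w)^{-1}$ is trivial when $v$ or $w$ is zero. So its Taylor series is $\partial_v(\varphi^{-1}\partial_w\varphi)$ plus terms of degree at least three, and $3l\geq r$.

\vspace{2mm} Now take a diagram
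\[
\begin{tikzcd}
\mathbf{Z} & \mathbf{Y} \arrow{l}[swap]{b} \arrow{r}{a} & \mathbf{X}
\end{tikzcd}
\]
and a phase $\cL$ on $\mathbf Y$ with differential $\alpha$. Put
\[
\Phi(K)=a_!(b^*K\otimes\cL)[r(d_Y-d_Z)],\qquad K\in\cD(Z).
\]
Let $\mathbf C$ be the $R_l$-scheme, not necessarily smooth, of triples $(y,\zeta,\eta)$ with $\zeta\in T^*_{b(y)}\mathbf Z$, $\eta\in T^*_{a(y)}\mathbf X$ and
\begin{equation}\label{critical}
\alpha_y+b^*\zeta-a^*\eta=0.
\end{equation}
It has projections $\rho\colon\mathbf C\rightarrow T^*\mathbf Z$ and $\iota\colon\mathbf C\rightarrow T^*\mathbf X$. We use the same letters for all maps induced by them. Fix a closed subset $\Omega\subseteq T^*\bar Z$, let $C_{\Omega}\subseteq\bar C$ be its preimage, and consider the following conditions.
\begin{itemize}
\item[(H1)] $\rho\colon\bar C\rightarrow T^*\bar Z$ is smooth of relative dimension $d_X-d_Z$ at every point of $C_{\Omega}$.
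\item[(H2)] $\iota\colon C_{\Omega}\rightarrow T^*\bar X$ is finite.
\item[(H3)] $\iota$ is injective on $C_{\Omega}$, and the fibres of $C_{\Omega}\rightarrow\Omega$ are non-empty and connected.
\end{itemize}

\begin{thm}\label{main}
Let $r\geq2$, and assume (H1) and (H2).
\begin{itemize}
\item[(i)] $\Phi\colon\cD_{\Omega}(Z)\rightarrow\cD(X)$ is $t$-exact, and $\Sp(\Phi K)=\iota(\rho^{-1}\Sp(K))$.
\end{itemize}
Assume also (H3), and let $K\in\cD_{\Omega}(Z)$ be a simple perverse sheaf.
\begin{itemize}
\item[(ii)] $\Phi(K)$ is a simple perverse sheaf, and it determines $K$ up to isomorphism.
\item[(iii)] $\DD\Phi(K)\cong\Phi'(\DD K)$, where $\Phi'$ is defined by the phase $\cL^{-1}$.
\end{itemize}
\end{thm}
\begin{proof}
Suppose first that $\mathbf X$, $\mathbf Y$ and $\mathbf Z$ are charts. For $x\in X$, write $s(x)$ for the value of the section at the image of $x$ in $X_{l'}$, and similarly on $Z$. Express $K$ in terms of $\widehat K$ by Fourier inversion. By base change, $\widehat{\Phi K}$ becomes a direct image from $Y\times R_l^{d_Z}\times R_l^{d_X}$. The complex pushed forward is the pull-back of $\widehat K$, shifted by $r(d_Y-d_Z)+ld_Z+ld_X$ and tensored with the line
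\begin{equation}\label{kernel}
\cL(y)\otimes\Psi\big(\langle\zeta,b(y)-s(b(y))\rangle-\langle\eta,a(y)-s(a(y))\rangle\big).
\end{equation}
By \eqref{first}, replacing $y$ by $y+\pi^{l'}v$ tensors \eqref{kernel} with $\Psi(\pi^{l'}\langle\alpha_y+b^*\zeta-a^*\eta,v\rangle)$. Integration over $v$ therefore imposes \eqref{critical} and shifts by $-2ld_Y$. On $\widehat C:=Y_{l'}\times_{Y_l}C_l$ the line \eqref{kernel} descends to a line $\cN$, and we obtain
\begin{equation}\label{half}
\widehat{\Phi K}\cong\hat\iota_!(\hat\rho^*\widehat K\otimes\cN)\big[l(d_X-d_Z)+(l'-l)(d_Y-d_Z)\big].
\end{equation}
Here $\hat\rho\colon\widehat C\rightarrow\widehat Z$ and $\hat\iota\colon\widehat C\rightarrow\widehat X$ are the natural maps. The computation remains valid if $Y$ and $\widehat C$ are replaced by their parts above a locally closed subset of $\bar Y$.

\vspace{2mm} Return to the general case. Let $K\in\cD_{\Omega}(Z)$, and let $\cV\subseteq T^*\bar X$ be open and lie above a chart. Suppose that no point of $C_{\Omega}\cap\iota^{-1}(\cV)$ lies above a certain closed subset of $\bar Y$. Then the part of $Y$ above this subset contributes nothing to $\widehat{\Phi K}|_{\cV}$: stratify it by pieces contained in charts, and use \eqref{half}.

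Fix $m\in T^*\bar X$. By (H2) the set $I=C_{\Omega}\cap\iota^{-1}(m)$ is finite. Choose charts of $\mathbf X$, $\mathbf Z$ and $\mathbf Y$ containing the images of $I$, with the last one mapping into the other two. Let $C'\subseteq\bar C$ be any open neighbourhood of $I$ above the chart of $\mathbf Y$. As $\iota$ is closed on $C_{\Omega}$, there is a neighbourhood $\cV$ of $m$ such that $C_{\Omega}\cap\iota^{-1}(\cV)\subseteq C'$. So $\widehat{\Phi K}|_{\cV}$ is given by \eqref{half}, with $C_l$ replaced by the preimage $S$ of $C'\cap\iota^{-1}(\cV)$. We are free to shrink $C'$, and $\cV$ with it.

\vspace{2mm} At a point $(y,\zeta,\eta)$ of $C'$, let $H$ be the matrix of partial derivatives of the left side of \eqref{critical} with respect to $y$. It is symmetric, since this $1$-form is closed for constant $\zeta$ and $\eta$. The tangent space of $\bar C$ is
\[
\{(v,\dot\zeta,\dot\eta)\mid Hv+db^t\dot\zeta-da^t\dot\eta=0\}.
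\]
By (H1), after shrinking $C'$, this space has dimension $d_X+d_Z$ and surjects onto the tangent space of $T^*\bar Z$. Equivalently, (Q1) holds for $db$, $da$ and $H$. By the Jacobian criterion, $\rho$ is then smooth over $R_l$ along $C'$. Next, suppose that $(v,\dot\zeta,0)$ is a tangent vector with $da(v)=0$. Then $(\dot\zeta,v)$ annihilates the image of the map in (Q1), so it is zero. Thus $\iota$ is unramified along $C'$. By (P1) and (H2) we conclude:
\begin{itemize}
\item[(a)] $\rho\colon S\rightarrow(T^*\mathbf Z)_l$ is smooth of relative dimension $l(d_X-d_Z)$.
\item[(b)] The part of $S$ above $C_{\Omega}$ is finite over the preimage of $\cV$ in $(T^*\mathbf X)_l$. Under (H3) it also maps injectively.
\end{itemize}

Let $V_Z$, $V_Y$, $V_X$ be the pull-backs to $S$ of $\widehat Z$, $\widehat C$, $\widehat X$. We claim that there are lines $\cN_Z$ on $V_Z$ and $\cN_X$ on $V_X$, independent of $K$, such that
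\begin{equation}\label{formula}
\widehat{\Phi K}|_{\cV}\cong\iota_!\Big(\cN_X\otimes\mathsf T\big(\cN_Z\otimes\rho^*\widehat K[l(d_X-d_Z)]\big)\Big).
\end{equation}
Here $\mathsf T$ is the identity if $r$ is even, and a functor as in Lemma~\ref{linear}(ii) if $r$ is odd. For even $r$ the three pull-backs equal $S$, and \eqref{formula} is \eqref{half}.

Let $r$ be odd. Use Teichm\"uller expansions to lift the universal triple on $S$ to $y_0\colon S\rightarrow Y$ and to covectors $\tilde\zeta$, $\tilde\eta$ with entries in $R_r$. With base points $b(y_0)$, $y_0$ and $a(y_0)$, the torsors $V_Z$, $V_Y$ and $V_X$ become trivial vector bundles. The maps between them become $db$ and $da$. The line \eqref{kernel} is the tensor product of
\[
\cL(y)\otimes\Psi\big(\langle\tilde\zeta,b(y)\rangle-\langle\tilde\eta,a(y)\rangle\big)
\]
with lines coming from $V_Z$ and $V_X$. So the displayed line descends to $V_Y$. Divide it by its restriction to the zero section, and call the result $\cQ$. Formula \eqref{second} applies to each factor, and shows that $\cQ$ is quadratic with form $H$. Here the required isomorphism descends to $V_Y\times_SV_Y$ by (P2). By Lemma~\ref{linear}(i), we may shrink $C'$ so that (Q2) holds on it for some $H_0$. Now \eqref{formula} follows from \eqref{half} and the projection formula.

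\vspace{2mm} Every operation in \eqref{formula} is $t$-exact, by (a), (b) and Lemma~\ref{linear}. The sets $\cV$ cover $T^*\bar X$, so $\Phi$ is $t$-exact. The functor $\mathsf T$ commutes with restriction to points of $S$, and above each point it kills no non-zero object. With (b) this gives the formula for $\Sp(\Phi K)$, and proves (i).

\vspace{2mm} Assume (H3), and let $K$ be simple. Consider the whole part of $C_l$ lying above $\Omega$ and above the chart of $\mathbf Z$. On it $\rho$ is smooth with non-empty connected fibres, by (H3), (P1) and the Jacobian argument above. So the shifted pull-back of $\widehat K$ is simple or zero, by (P2). We then restrict to $S$ and perform the remaining operations in \eqref{formula}. By (P4), Lemma~\ref{linear} and (P3), the result $\widehat{\Phi K}|_{\cV}$ is simple or zero. The same references show that, when it is non-zero, it determines $\widehat K$ on the chart, and hence $K$.

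The image of $\Sp(K)$ in $\Omega$ is irreducible by Lemma~\ref{local}(ii). The map $C_{\Omega}\rightarrow\Omega$ is open with irreducible fibres. So $\WF(\Phi K)$ is irreducible by (i) and (P1), and $\Phi K$ is simple by Lemma~\ref{local}(iii). This proves (ii).

\vspace{2mm} Finally, repeat the construction with $\cL^{-1}$, $\DD K$ and $\psi^{-1}$. The differential $\alpha$, the scheme $\mathbf C$ and the wave front set are unchanged, and all lines are replaced by their inverses. So \eqref{formula} is replaced by its Verdier dual. The simple perverse sheaves $\DD\Phi(K)$ and $\Phi'(\DD K)$ thus have isomorphic non-zero transforms on some $\cV$. Part (iii) follows from Lemma~\ref{local}(ii).
\end{proof}

\section{Generic character sheaves on affine groups}\label{sec:groups}

Let $\mathbf G$ be a smooth affine group scheme with connected special fibre, and let $\mathbf P$ be a smooth closed subgroup. If $G$ acts on $W$ and $N$ is a $P$-equivariant complex on $W$, then $\Ql\boxtimes N$ descends to $G\times^PW$. We write $\Av(N)$ for its $!$-direct image to $W$. We let $G$ act on itself by conjugation, and extend complexes on subgroups by zero.

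\vspace{2mm} Let $\lambda\colon\mathbf P\rightarrow\mathbf A$ be a homomorphism, and let $E$ be a multiplicative line on $A$. Let $\xi\in\fg^*$ extend $\overline{dE}\circ d\lambda$.

\begin{prop}\label{group}
Suppose that
\begin{itemize}
\item[(i)] the stabiliser of $\xi$ in $\bar G(k)$ is connected and contained in $\bar P$;
\item[(ii)] the orbit map $\bar P\rightarrow\xi+\fp^{\perp}$ is smooth and surjective;
\item[(iii)] the orbit $\bar G\xi$ is closed.
\end{itemize}
Then $\Av(\lambda^*E)[\dim G]$ is a simple perverse sheaf on $G$.
\end{prop}
\begin{proof}
We apply Theorem~\ref{main} with $\mathbf Z$ a point, $\mathbf Y=\mathbf G\times^{\mathbf P}\mathbf P$, $a(h,g)=hgh^{-1}$ and $\varphi(h,g)=\lambda(g)$. Trivialise $T^*\bar G$ by left translation. At $(1,g)$ the differential of $a$ is $(\gamma,\delta)\mapsto(\mathrm{Ad}(g)^{-1}-1)\gamma+\delta$. So the fibre of $\bar C$ over the base point of $\bar G/\bar P$ is the scheme
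\[
\{(g,\eta)\in\bar P\times(\xi+\fp^{\perp})\mid g\eta=\eta\}.
\]
By (ii), the stabiliser $J$ of $\xi$ in $\bar P$ is smooth, and this scheme is $\bar P\times^JJ$. By (i), $\bar C=\bar G\times^JJ$ is smooth and connected of dimension $d_G$, and $\iota(h,g)=(hgh^{-1},h\xi)$ is injective. The map $\iota$ is a closed immersion into $\bar G\times\bar G/J$, followed by the map induced by $\bar G/J\rightarrow\fg^*$. The latter is finite by (i) and (iii). Thus (H1)--(H3) hold.
\end{proof}

Condition (ii) is Pukanszky's condition from the orbit method. For $\mathbf G$ reductive and $\mathbf P$ a Borel subgroup, the proposition recovers the solution of Lusztig's conjecture in \cite{BC24}.

\section{Generic character sheaves on spherical varieties}\label{sec:sph}

From now on $\mathbf G$ is reductive. Let it act on $\mathbf X$, and let $\mu\colon T^*\bar X\rightarrow\fg^*$ be the moment map.

\begin{defi}
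A \emph{big cell} of $\mathbf X$ consists of a parabolic subgroup $\mathbf P=\mathbf L\mathbf U$, a smooth surjective homomorphism $\lambda\colon\mathbf L\rightarrow\mathbf A$ onto a torus, with kernel $\mathbf L_0$, and a $\mathbf P$-stable open subscheme $\mathbf X^{\circ}\cong\mathbf P/\mathbf L_0$.
\end{defi}

Fix a big cell. Then $\mathbf X^{\circ}\cong\mathbf U\times\mathbf A$. We also write $\lambda$ for the projections of $\mathbf P$ and $\mathbf X^{\circ}$ to $\mathbf A$. Embed $\fa^*$ in $\mathfrak l^*$ by $d\lambda$, and $\mathfrak l^*$ in $\fg^*$ by extension by zero on the root spaces outside $\mathfrak l$.

\vspace{2mm} Call $\zeta\in\fa^*$ \emph{regular} if it is non-zero on the differential of every coroot outside $\mathbf L$. In that case
\begin{equation}\label{free}
\bar U\longrightarrow\zeta+\fp^{\perp},\quad u\mapsto u\zeta,\quad\text{is an isomorphism.}
\end{equation}
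Indeed, its differential at $1$ is invertible, and it is equivariant for a central cocharacter of $\bar L$ which contracts both sides. The map $m_{\zeta}\colon x\mapsto\mu((\lambda^*\zeta)_x)$ from $\bar X^{\circ}$ to $\zeta+\fp^{\perp}$ is $\bar P$-equivariant. Hence
\begin{equation}\label{split}
(m_{\zeta},\lambda)\colon\bar X^{\circ}\longrightarrow(\zeta+\fp^{\perp})\times\bar A\quad\text{is an isomorphism.}
\end{equation}
Both statements hold in families over the regular locus. For regular $\xi$, put
\[
\Lambda=\{(\lambda^*\xi)_x\mid m_{\xi}(x)=\xi\}\subseteq T^*\bar X.
\]
This is an $\bar L$-orbit isomorphic to $\bar A$. It is a flat in the sense of Knop \cite{Kno94}, from whom we take this description of the big cell.

\begin{defi}\label{generic}
An element $\xi\in\fa^*$ is \emph{generic} if
\begin{itemize}
\item[(G1)] it is regular, and its stabiliser in $\bar G(k)$ is $\bar L(k)$;
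\item[(G2)] $\Lambda$ is closed in $T^*\bar X$.
\end{itemize}
\end{defi}

\begin{remark}
The connected centre of $\bar L$ is transitive on $\Lambda$. So a boundary point of $\Lambda$ lies above a point of $\bar X$ whose stabiliser in this torus has an identity component $S\not\subseteq\bar L_0$, taken with its reduced structure. Moreover $\xi$ vanishes on $\mathrm{Lie}(S)$. Only finitely many $S$ occur, so (G2) holds outside a finite union of linear subspaces. These subspaces are proper in characteristic zero.

A smooth quasi-affine spherical variety in characteristic zero has a big cell by the local structure theorem \cite{BLV86}, and a general $\xi$ satisfies (G1) by \cite{Kno94}. So if the variety is defined over a number field, its reductions at almost all primes have big cells and generic elements. No restriction on the characteristic is used below.
\end{remark}

Fix a generic $\xi$. Its orbit $O$ is closed, being the image of the proper map $\bar G\times^{\bar P}(\xi+\fp^{\perp})\rightarrow\fg^*$. Put
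\[
\mathbf W=\mathbf X\times\mathbf X,\qquad\mathbf W^{\circ}=\mathbf X^{\circ}\times\mathbf X^{\circ},\qquad\Sigma=\bar G\cdot(\Lambda\times-\Lambda)\subseteq T^*\bar W,
\]
where $\mathbf G$ acts diagonally. Consider the diagram
\[
\begin{tikzcd}
\mathbf{A} & \mathbf Y=\mathbf{G}\times^{\mathbf P}\mathbf W^{\circ} \arrow{l}[swap]{b} \arrow{r}{a} & \mathbf{W},
\end{tikzcd}
\]
in which $b(g,x,x')=\lambda(x)\lambda(x')^{-1}$ and $a$ is the action map. We also write $b$ for its restriction to $\mathbf W^{\circ}$. Let $\Phi$ be the functor given by the trivial phase, and let $\Omega=\bar A\times\{\xi\}$. Thus $\Phi(N)\sim\Av(j_!b^*N)$, where $j\colon W^{\circ}\rightarrow W$ is the inclusion.

\begin{defi}
The \emph{generic character sheaves} of $\mathbf X$ attached to $\xi$ are the complexes $K^E=\Phi(E[\dim A])$, where $E$ is a multiplicative line on $A$ with $\overline{dE}=\xi$.
\end{defi}

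\begin{thm}\label{sph}
\begin{itemize}
\item[(i)] $\Phi\colon\cD_{\Omega}(A)\rightarrow\cD_{\Sigma}(W)$ is $t$-exact. It sends simple perverse sheaves to simple $G$-equivariant perverse sheaves, and non-isomorphic ones to non-isomorphic ones. In particular every $K^E$ is simple perverse.
\item[(ii)] If $\bar L_0$ is connected, then every simple $G$-equivariant perverse sheaf in $\cD_{\Sigma}(W)$ is obtained in this way.
\end{itemize}
\end{thm}
\begin{proof}[Proof of (i)]
Above the base point of $\bar G/\bar P$, equation \eqref{critical} has two parts. Along $\bar W^{\circ}$ it says that the covector at $(x,x')$ is $(\lambda^*\zeta,-\lambda^*\zeta)$. Along $\bar G$ it says that $m_{\zeta}(x)=m_{\zeta}(x')$. By \eqref{split}, $\rho$ is smooth above the regular $\zeta$, with connected fibres of dimension $2d_U+d_A=d_W-d_A$. Moreover
\[
C_{\Omega}=\bar G\times^{\bar L}(\Lambda\times-\Lambda).
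\]
By (G2) this is closed in $\bar G/\bar L\times T^*\bar W$. By (G1) the map $\bar G/\bar L\rightarrow\fg^*$ is a closed immersion, with image $O$. The $\bar G/\bar L$-coordinate of a point of $C_{\Omega}$ is therefore recovered by applying $\mu$ to its first covector. So $\iota$ maps $C_{\Omega}$ isomorphically onto $\Sigma$, which is closed. Now apply Theorem~\ref{main}.
\end{proof}

For (ii) we need a lemma. It compares two idempotents which also play the central role in \cite{BC24}; we give a direct proof. Let $\cE$ be the multiplicative line on $UL^{r-1}$ which is trivial on $U$ and equals $\Psi(\pi^{r-1}\xi)$ on $L^{r-1}=\mathfrak l$. It is equivariant under conjugation by $P$.

\begin{lemm}\label{springer}
The complex $\cS=\Av(\cE)$ is supported on $G^{r-1}=\fg$, and its Fourier transform is a shift of the constant sheaf on $O$.
\end{lemm}
\begin{proof}
Suppose that $\cS_{g,\eta}\neq0$. Integrate over $G^{r-1}$ first, for a fixed point of $G/P$. We find that, after a conjugation, $g\in UG^{r-1}$ and $\eta\in\xi+\fp^{\perp}$. By \eqref{free} we may assume that $\eta=\xi$.

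Suppose that $g\in G^i\setminus G^{i+1}$ with $i\leq r-2$. Let $t\in G^{r-1-i}$ have leading term $\bar t\in\fg$. Conjugation by $t$ acts on $gG^{r-1}$ by a translation. The translation is by $(\mathrm{Ad}(\bar g)^{-1}-1)\bar t$ if $i=0$. It is by $[\bar t,\bar u]$ if $i>0$, where $\bar u\in\mathfrak u\setminus\{0\}$ is the leading term of $g$. Since $\cS$ is equivariant and $\cS_{g,\xi}\neq0$, the form $\xi$ kills all these translations. So $\xi$ is fixed by $\bar g\in\bar U\setminus\{1\}$, or is killed by $\bar u$. Both contradict \eqref{free}. Hence $\cS$ is supported on $G^{r-1}$.

On $G^{r-1}$, the Fourier transform of $\cS$ is a shift of the direct image of the constant sheaf on
\[
\{(hP,\eta)\in G/P\times\fg^*\mid\eta\in\bar h(\xi+\fp^{\perp})\}.
\]
This variety is a tower of affine space bundles over $\bar G\times^{\bar P}(\xi+\fp^{\perp})=\bar G/\bar L=O$.
\end{proof}

We write $*$ for $!$-convolution with respect to the action of $G$ on the \emph{first} factor of $W$, and $\mu_1$ for the moment map of this action. Let $\mathcal F$ be a $P$-equivariant complex on $G$, and let $M$ be a $G$-equivariant complex on $W$. Base change gives
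\begin{equation}\label{average}
\Av(\mathcal F)*M\cong\Av(\mathcal F*M).
\end{equation}
If $\mathcal F$ is supported on $G^{r-1}$, the K\"unneth formula gives
\begin{equation}\label{cut}
(\mathcal F*M)_{w,\eta}\cong\mathcal F_{1,\mu_1(\eta)}\otimes M_{w,\eta}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{sph}(ii)]
Let $M\in\cD_{\Sigma}(W)$ be simple perverse and equivariant. The restriction map from the constant sheaf on $\fg^*$ to that on $O$ gives a map from the skyscraper at $1$ to a shift of $\cS$. We have $\mu_1(\Sigma)=O$. So by \eqref{cut}, the convolution of $M$ with the cone of this map has empty wave front set. Thus
\[
M\sim\cS*M\cong\Av(\cE*M).
\]

Next we show that the stalks of $\cE*M$ vanish outside $W^{\circ}$. Up to a shift, $\cE$ is the convolution of the constant sheaf on $U$ with $\cE|_{P^{r-1}}$. As $U$ preserves $W^{\circ}$, it is enough to treat $\cE|_{P^{r-1}}*M$. Suppose that this has a non-zero stalk at $w$. By \eqref{cut} there is a point $\eta\in\Sigma$ above $\bar w$ with $\mu_1(\eta)\in\xi+\fp^{\perp}$. Write $\eta\in g(\Lambda\times-\Lambda)$. Then $g\xi\in\bar U\xi$, so $g\in\bar P$ by (G1), and $w\in W^{\circ}$.

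The perverse cohomology sheaves of $j^*(\cE*M)$ are equivariant for the diagonal $P$ and for $U$ acting on the first factor. The group $(U\times U)\rtimes L$ generated by these is transitive on the fibres of $b$. Along the section $A\times\{1\}$ of $b$ its stabiliser is the connected group $L_0$. Hence these sheaves are shifted pull-backs of perverse sheaves $N_i$ on $A$. They are also equivariant for $L^{r-1}$ against $\cE$, so $N_i\in\cD_{\Omega}(A)$.

Apply $\Av\circ j_!$ to the perverse truncations of $j^*(\cE*M)$ in the $P$-equivariant derived category. By (i), the $\Phi(N_i)$ are the perverse cohomology sheaves of $M$, up to renumbering. Again by (i), exactly one $N_i$ is non-zero, it is simple, and $M\cong\Phi(N_i)$.
\end{proof}

For connected $\bar L_0$, the proof also shows that
\begin{equation}\label{inverse}
\cE*\Phi(N)\sim j_!b^*N\qquad\text{for every simple perverse }N\in\cD_{\Omega}(A).
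\end{equation}

\section{Characteristic functions}\label{sec:fun}

In this section $\bar L_0$ is connected. We assume that $\mathbf G$, $\mathbf X$, the action and $\lambda\colon\mathbf L\rightarrow\mathbf A$ are defined over $\cO/\pi^r$, with Frobenius $F$, and that $\xi$ and $\Lambda$ are $F$-stable. We do \emph{not} assume that $\mathbf P$ or $\mathbf X^{\circ}$ is $F$-stable. So non-split series are included.

\vspace{2mm} Let $\Theta$ be the set of characters $\theta$ of $A^F$ whose restriction to $(A^{r-1})^F=\fa^F$ is $\psi(\pi^{r-1}\xi)$. Then
\begin{equation}\label{count}
|\Theta|=|\bar A^F|\,q^{(r-2)d_A}.
\end{equation}
Let $E^{\theta}$ be the multiplicative line with characteristic function $\theta$, and write $K^{\theta}$ for $K^{E^{\theta}}$.

\begin{lemm}
For $\theta\in\Theta$ we have $F^*K^{\theta}\cong K^{\theta}$.
\end{lemm}
\begin{proof}
The sheaf $K'=F^*K^{\theta}$ is the generic character sheaf attached to the conjugate big cell. This has a parabolic subgroup $\mathbf P'$, and the same $\mathbf L$, $\lambda$, $\xi$, $\Lambda$ and $E^{\theta}$. Let $\mathcal I$ and $\mathcal I'$ be the complexes $\Av(\lambda^*E^{\theta})$ on $G$, formed with $P$ and $P'$. Both are shifted simple perverse sheaves by Proposition~\ref{group}. Above the open set of elements with regular semisimple reduction, $G\times^LL\rightarrow G\times^PP$ is an isomorphism, and likewise for $P'$. So $\mathcal I$ and $\mathcal I'$ have the same non-zero restriction to this set, and $\mathcal I\cong\mathcal I'$.

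By Theorem~\ref{sph}(ii) we can write $K'=\Phi(N)$. We have $\lambda^*E^{\theta}*\cE\sim\lambda^*E^{\theta}$. So \eqref{average} and \eqref{inverse} give
\[
\mathcal I*K'\sim\Av(\lambda^*E^{\theta}*j_!b^*N).
\]
The convolution on the right vanishes outside $W^{\circ}$. It is equivariant for the diagonal $P$, and for $P$ acting on the first factor against $\lambda^*E^{\theta}$. So its perverse cohomology sheaves on $W^{\circ}$ are sums of copies of a shift of $b^*E^{\theta}$. Hence every perverse constituent of $\mathcal I*K'$ is $K^{\theta}$.

Now make the same computation with $P'$ and $\mathcal I'$. This time $N\sim E^{\theta}$, and the convolution has stalks $R\Gamma_c(P',\Ql)\neq0$, up to a shift. So $K'$ is a constituent of $\mathcal I'*K'\cong\mathcal I*K'$, and $K'\cong K^{\theta}$.
\end{proof}

Fix an isomorphism $\Ql\cong\mathbb C$. The sheaf $K^{\theta}$ is simple, and it is mixed for a power of $F$. By \cite[5.3.4]{BBD} we can choose $F^*K^{\theta}\cong K^{\theta}$ so that it is pure of weight zero. Let $\chi_{\theta}$ be the resulting characteristic function on $W^F=X^F\times X^F$.

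\vspace{2mm} The $G^F$-invariant functions on $W^F$ form the Hecke algebra $\mathrm{End}_{G^F}\mathbb C[X^F]$. Let $\cH_{\Sigma}$ be the subspace of those $f$ such that
\[
\sum_{v\in(T_{\bar w}\bar W)^F}f(w+\pi^{r-1}v)\,\psi(-\pi^{r-1}\langle\eta,v\rangle)=0
\]
for all $w\in W^F$ and $\eta\in(T^*_{\bar w}\bar W)^F$ with $(\bar w,\eta)\notin\Sigma$.

\begin{thm}\label{basis}
The functions $\chi_{\theta}$, $\theta\in\Theta$, form an orthogonal basis of $\cH_{\Sigma}$.
\end{thm}
\begin{proof}
They lie in $\cH_{\Sigma}$ by the trace formula. We show that they are orthogonal, that they are non-zero, and that $\dim\cH_{\Sigma}\leq|\Theta|$.

\vspace{2mm} Let $\theta\neq\theta'$. By \cite[Lemma 1.8.1]{Kat05}, $\overline{\chi_{\theta'}}$ is the characteristic function of $\DD K^{\theta'}$. So it suffices to show that $R\Gamma_c(W,K^{\theta}\otimes\DD K^{\theta'})=0$. Put $E'=(E^{\theta'})^{-1}$. By Theorem~\ref{main}(iii) this complex is a shift of $R\Gamma_c(Y,a^*K^{\theta}\otimes b^*E')$. Each fibre of $Y\rightarrow G/P$ contributes $R\Gamma_c(W^{\circ},K^{\theta}\otimes b^*E')$. The line $b^*E'$ is equivariant against $\cE^{-1}$ for the group $UL^{r-1}$, which is an affine space. So replacing $K^{\theta}$ by $\cE*K^{\theta}$ only shifts this contribution. By \eqref{inverse} it becomes a shift of $R\Gamma_c(W^{\circ},b^*(E^{\theta}\otimes E'))$. This is zero, since $b$ is a trivial fibration and $E^{\theta}\otimes E'$ is a non-trivial multiplicative line.

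\vspace{2mm} By Theorem~\ref{main}(i), $\Sp(K^{\theta})$ is the image under $\iota$ of the $R_l$-points of the smooth scheme $\rho^{-1}(\mathbf A\times\{dE^{\theta}\})$. The map $\iota$ is injective and unramified on this scheme. So the images of $\Sp(K^{\theta})$ in the $(T^*\mathbf W)_i$ form an $F$-stable tower over $\Sigma$, whose fibres are affine subspaces. The $\bar A$-torsor $\Lambda$ has a rational point by Lang's theorem, so $\Sigma^F\neq\emptyset$. Climbing the tower, we find $m\in\Sp(K^{\theta})^F$.

Use a chart defined over $\cO/\pi^r$, and let $M$ be the restriction of $\widehat{K^{\theta}}$ to the fibre above $m$. The restriction of $\widehat{E^{\theta}}$ to the corresponding fibre is a shifted line on a point or an affine space. By \eqref{formula} and the full faithfulness in Lemma~\ref{linear}, we have $R\mathrm{Hom}(M,M)=\Ql$. Thus $R\Gamma_c(M\otimes\DD M)$ is one-dimensional. By the trace formula the characteristic function of $M$ is non-zero. It is a partial Fourier transform of $\chi_{\theta}$, so $\chi_{\theta}\neq0$.

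\vspace{2mm} For $m=(w,\eta)\in(T^*\mathbf W)_l^F$, let $\cH_m$ be the space of functions on $W^F$ which are supported above $w$ and satisfy $f(x+\pi^{l'}v)=\psi(\pi^{l'}\langle\eta,v\rangle)f(x)$. The group $G^F$ permutes these spaces, and
\[
\cH_{\Sigma}=\Big(\bigoplus_{\bar m\in\Sigma}\cH_m\Big)^{G^F}.
\]
Let $\mu_W$ be the moment map of the diagonal action on $T^*\mathbf W$. The group $(G^{l'})^F$ acts on $\cH_m$ through the character given by $\mu_W(m)$. So only the $m$ with $\mu_W(m)=0$ contribute.

By (G1) and \eqref{split}, a point of $\Lambda\times-\Lambda$ has stabiliser $\bar L_0$ and infinitesimal stabiliser $\mathfrak l_0$. Hence
\begin{equation}\label{orbit}
\dim\fg\bar m=d_W-d_A\qquad(\bar m\in\Sigma).
\end{equation}
The $\bar G$-orbits on $\Sigma$ are parametrised by $\bar A$, and the stabilisers are connected. So there are $|\bar A^F|$ orbits of $\bar G^F$ on $\Sigma^F$. Consider the lifts of a rational zero of $\mu_W$ from level $i$ to level $i+1\leq l$. If there are any, they form an affine space under $(\ker d\mu_W)^F$, of dimension $2d_W-\dim\fg\bar m$. The group $(G^i)^F$ acts on it by all translations in $(\fg\bar m)^F$, with $q^{2d_A}$ orbits by \eqref{orbit}. So the contributing $m$ form at most $|\bar A^F|q^{2(l-1)d_A}$ orbits. For even $r$ we have $\dim\cH_m=1$, and we are done by \eqref{count}.

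For odd $r$ it remains to show that the $(G^l)^F$-invariants of $\cH_m$ have dimension at most $q^{d_A}$. In rational coordinates, $\cH_m$ is a sum of one-dimensional spaces indexed by the classes $x_0+\pi^lv$ modulo $\pi^{l'}$, where $v\in(T_{\bar w}\bar W)^F$. An element $g\in(G^l)^F$ with leading term $\gamma$ translates $v$ by $\gamma\bar w$. Suppose that $\gamma\bar w=0$, and let $D_{\gamma}$ be the linear part of the vector field of $\gamma$ at $\bar w$. Then
\[
g(x_0+\pi^lv)=gx_0+\pi^lv+\pi^{r-1}D_{\gamma}v.
\]
So $g^{-1}$ acts on the space indexed by $v$ by $c_g\,\psi(\pi^{r-1}\langle\bar\eta,D_{\gamma}v\rangle)$, with $c_g$ independent of $v$. Up to sign, $\bar\eta\circ D_{\gamma}$ is the vertical tangent vector $\gamma\bar m$. These covectors therefore form a space of dimension $\dim\fg\bar m-\dim\fg\bar w$. All invariant functions are supported on one affine subspace of this codimension. Their supports are unions of cosets of $(\fg\bar w)^F$, and on each coset they are determined by one value. So the invariants have dimension at most $q^{d_W-\dim\fg\bar m}=q^{d_A}$.
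\end{proof}

\begin{expl}
If the big cell is defined over $\cO/\pi^r$, then up to a scalar
\[
\chi_{\theta}(x,x')=\sum_{\substack{g\in G^F/P^F\\ g^{-1}x,\ g^{-1}x'\in X^{\circ}}}\theta(\lambda(g^{-1}x))\,\theta(\lambda(g^{-1}x'))^{-1}.
\]
This is a spherical function of $\mathrm{Ind}_{P^F}^{G^F}(\theta\circ\lambda)$.

If $\mu^{-1}(\xi)=\Lambda$, then $\cH_{\Sigma}$ is the full endomorphism algebra of the part of $\mathbb C[X^F]$ on which $(G^{r-1})^F$ acts through characters in $O^F$. This holds for a reductive group viewed as a variety for its square. In that case $\cH_{\Sigma}$ is the space of class functions lying over one regular semisimple orbit.

The group $\bar L_0$ is also connected for $\mathrm{GL}_{2n}/\mathrm{Sp}_{2n}$, where it is $\mathrm{SL}_2^n$, and for $(\mathrm{GL}_n\times\mathrm{GL}_{n+1})/\mathrm{GL}_n$, where it is trivial.
\end{expl}

\section{Restriction and Frobenius reciprocity}\label{sec:res}

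Let $r=2l$, and let $\mathbf T\subseteq\mathbf M$ be a maximal torus and a Levi subgroup of $\mathbf G$. Let $E$ be a multiplicative line on $T$ such that $\overline{dE}$ satisfies (G1) with $\mathbf L=\mathbf A=\mathbf T$. We recall two definitions from \cite{Che16}. There the groups $TG^l$ and $MG^l$ are written $TU^{\pm}$ and $MU^{\pm}$; they have natural projections to $T$ and $M$. Let $K$ be the $!$-direct image to $G$ of the pull-back of $E$ to
\[
Z_T=\{(g,xTG^l)\mid x^{-1}gx\in TG^l\},
\]
shifted by $\dim G$. The functor $\mathrm{res}^G_M$ is restriction to $MG^l$ followed by $!$-direct image to $M$. The Frobenius reciprocity of \cite[Proposition 7.1]{Che16} applies to an equivariant perverse sheaf whose image under $\mathrm{res}^G_M$ lies in $\cD^{\leq0}(M)$. This property is stated there as an expectation for generic character sheaves.

\begin{prop}
Both $K$ and $\mathrm{res}^G_MK$ are perverse. In particular, Frobenius reciprocity holds for $K$.
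\end{prop}
\begin{proof}
The first assertion is the case $\mathbf M=\mathbf G$ of the second. Put $\mathbf D=\mathbf G\times^{\mathbf T}\mathbf T$, so that $Z_T=D_l\times_{G_l}G$. Along the fibre above $(x,t)\in D_l$, the pull-back of $E$ is the line given by the covector $x\cdot dE$. So on each chart $\widehat K\cong\iota_!\cN[ld_G]$, where $\cN$ is a line on $D_l$ and $\iota(x,t)=(xtx^{-1},x\cdot dE)$. By (G1) and (P1), $\iota$ is a closed immersion.

The projection $MG^l\rightarrow M$ is a map of torsors over $M_l$. Its linear part is the projection of Lie algebras. So on each chart, up to a line, the transform of $\mathrm{res}^G_MK$ is the restriction of $\widehat K[l(d_M-d_G)]$ to $M_l\times(\mathrm{Lie}(\mathbf M)^*)_l$.

Let $\mathbf S$ be the connected centre of $\mathbf M$. By (G1) the stabiliser of $dE$ has special fibre $\bar T$, so by Nakayama's lemma it is $\mathbf T\otimes R_l$. Therefore $x\cdot dE$ lies in $\mathrm{Lie}(\mathbf M)^*$ if and only if $x\mathbf T$ is fixed by $\mathbf S$. In that case $x\mathbf Tx^{-1}\subseteq\mathbf M$. The fixed scheme $(\mathbf G/\mathbf T)^{\mathbf S}$ is smooth of pure relative dimension $d_M-d_T$. So the preimage of $M_l\times(\mathrm{Lie}(\mathbf M)^*)_l$ in $D_l$ is smooth of pure dimension $ld_M$. The transform of $\mathrm{res}^G_MK$ is a line on this closed subvariety, shifted by $ld_M$. Hence it is perverse.
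\end{proof}

\section{Further remarks}\label{sec:rem}

Theorem~\ref{main} has no analogue for $r=1$. For example, take $\mathbf Y=\mathbb G_m$, with $\mathbf X$ and $\mathbf Z$ points, and the phase given by $\psi$. The scheme $\mathbf C$ is empty, so $\Phi=0$ for $r\geq2$. For $r=1$ the corresponding cohomology is one-dimensional.

\vspace{2mm} Our results concern generic parameters only, and do not give a basis of the whole Hecke algebra. Within the generic part, two cases are not covered by Theorems~\ref{sph}(ii) and \ref{basis}. One is that of a disconnected $\bar L_0$, where the simple perversity holds but further sheaves are needed. The other is that of the orbits of $\bar L$ on $\mu^{-1}(\xi)$ other than $\Lambda$, when such orbits exist. We have also not identified the $\chi_{\theta}$ in the non-split case with spherical functions of higher Deligne--Lusztig representations; for the group case see \cite{Che16}, \cite{BC24} and \cite{Yu26}.

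\end{document}
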